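# Strata of differentials of large genus are of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for $g\ge 300$, every non-hyperelliptic component of every projectivized stratum of holomorphic or meromorphic $k$-differentials, with labelled zeros and poles, is of general type. The bound is independent of $k$ and of the signature.

## 1. Introduction

We work over $\mathbb C$. Let $k\ge1$, and let $\mu=(m_1,\dots,m_n)$ be nonzero integers with sum $k(2g-2)$. The projectivized stratum is
$$\mathcal H^k_g(\mu)=\Big\{(C,z_1,\dots,z_n)\in\mathcal M_{g,n}:\ \omega_C^{k}\cong\mathcal O_C\big(\textstyle\sum m_iz_i\big)\Big\}.$$
A component is *hyperelliptic* if its curves are hyperelliptic and $\sum m_iz_i$ is invariant under the involution. Such components are unirational: by a dimension count, the markings impose at most three linear conditions on $f$ in the equation $y^2=f(x)$.

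**Theorem.** *Let $g\ge300$. For all $k$ and $\mu$, the coarse moduli space of every non-hyperelliptic component of $\mathcal H^k_g(\mu)$ is of general type.*

This determines the Kodaira dimension of every component of every stratum of large genus. In particular, all but finitely many non-hyperelliptic components of strata of holomorphic abelian or quadratic differentials are of general type.

**Previous results.** Holomorphic abelian strata are uniruled for $g\le9$, and holomorphic quadratic strata for $3\le g\le 6$ [Ba, Bu1, Bu2]. Many meromorphic abelian strata with $g\le5$ are unirational [CR]. General type was known for the following holomorphic abelian strata:

- in large genus, strata with enough zeros to dominate $\mathcal M_g$ (Gendron [Ge]; see also [CCM]);
- the odd minimal strata for $g\ge13$, and, in large genus, certain strata with few zeros or nearly equal zero orders, even spin components excluded (Chen–Costantini–Möller [CCM]);
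- the even minimal strata for $g=31$ and $g\ge33$ (Bud–Chen–Möller [BCM]).

General holomorphic signatures and the meromorphic case are left open in [CCM]. For meromorphic differentials, or for $k\ge2$, I know of no earlier general type result in large genus for strata that do not dominate $\mathcal M_g$.

The bound 300 is not optimized. The labels are necessary, since the unlabelled principal stratum is birational to a projective bundle.

**Method.** As in [HM] and [CCM], we write the canonical class as a big class plus pseudo-effective classes. Section 2 builds on Bud's theorems [Bu2] to show that no non-hyperelliptic component lies in a divisor of slope close to 6. Section 3 computes the canonical class of an arbitrary smooth model by means of a logarithmic connection. Section 4 bounds the negative term of that formula by averaging theta divisors. These are versions of the generalized Weierstrass divisors of [CCM], where averaging was proposed. Section 5 proves an estimate of Reid–Tai type that is uniform in $k$.

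**Conventions and cited results.** A component consisting of powers is a component of a stratum with smaller $k$. So we may fix a *primitive* non-hyperelliptic component $Z$, with $g\ge300$. Put $a_i=m_i/k$. Put $\varepsilon=1$ if $k=1$ and all $m_i>0$, and $\varepsilon=0$ otherwise. Besides standard facts on $\overline{\mathcal M}_{g,n}$ and limit linear series, we use the following.

**(F1)** $Z$ is a smooth stack of dimension $2g-3+n+\varepsilon$. A twisted $k$-differential can be smoothed if it satisfies the global residue condition. This condition imposes nothing on a connected upper part that contains a marked pole, or a component where the differential is not a $k$-th power [BCGGM].

**(F2)** For $g\ge5$, up to relabelling, a stratum has at most one primitive non-hyperelliptic component, except in the *spin cases*, where it has at most two. The spin cases are: $k$ is odd and all $m_i$ are even; or $k=1$ and $\mu$ consists of positive even entries and two entries $-1$. For $k\le2$ see [KZ, Bo, La, CG]. For $k\ge3$ this is Theorem 1.1 of the preprint [AA], which we use only for those $k$.

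**(F3)** For a pencil of degree $d$ on a curve of genus $\gamma$, with vanishing orders $b_0<b_1$ at a point $y$, put $\rho=2d-\gamma-1-b_0-b_1$. Let $\gamma\ge3$ and $d\le\gamma+1$. At a general primitive point of $\mathcal H^2_\gamma(4\gamma-4)$, every such pencil has $\rho\ge0$. At a general point of the odd component of $\mathcal H^1_\gamma(2\gamma-2)$, this holds whenever $b_1<d$ [Bu2, Theorems 2.2 and 1.1]. In both cases $h^0((\gamma-1)y)=1$; for the second see [Bul].

## 2. Brill–Noether theory

**Lemma 2.1.** *An effective $\mathbb Q$-divisor $\mathfrak B$ on $\overline{\mathcal M}_g$ of class*
$$6.12\,\lambda-\delta_0-5.8\sum_{i\ge1}\delta_i \tag{2.1}$$
*has multiplicity at least $g-1$ along the hyperelliptic and bielliptic loci.*

*Proof.* Let $B$ have genus $h\in\{0,1\}$, and let $A$ be a line bundle of degree $g+1-2h$ on $B$. Pull back a general pencil in $|2A|$ by a general double cover $\mathbb P^1\to\mathbb P^1$, and form the double cover of $B\times\mathbb P^1$ branched along it. These families cover the locus in question. They have $\lambda=g-h$, $\delta_0=8g+4-12h$, and $\delta_i=0$ for $i\ge1$.

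The conormal bundle $N^\vee$ of the locus restricts to the anti-invariant part of $\pi_*\omega^2$, which is $H^0(2K_B+A)\otimes\mathcal O(1)$. Clear denominators. If the multiplicity is $s$, the leading term of the equation of $\mathfrak B$ is a nonzero section of $\mathcal O(\mathfrak B)\otimes\mathrm{Sym}^sN^\vee$. Hence $s\ge-\deg\mathfrak B$. For the class (2.1), $-\deg\mathfrak B\ge1.88(g-1)$. ∎

A *rounding* is a choice of integers $d_i\in\{\lfloor a_i/2\rfloor,\lceil a_i/2\rceil\}$ with $\sum d_i=g-1$.

**Proposition 2.2.**

1. *At a general point of $Z$, every rounding has $h^0(\sum d_iz_i)\le1+\varepsilon$.*
2. *Some effective $\mathbb Q$-divisor $\mathfrak B$ of class (2.1) does not contain the image of $Z$.*
3. *The general pointed curve in $Z$ has no nontrivial automorphism.*

*Proof.* We construct components with properties 1 and 2, and check that they exhaust the list in (F2).

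Take a chain $X=B\cup E_{h+1}\cup\dots\cup E_g$. Here $(B,y_h)$ has genus $h$, and $E_j$ is elliptic with points $y_{j-1},y_j$. Choose $B$ as follows.

- (i) If $k\ge3$, take $h=2$, with $K_B-2y_2$ of exact order $k$. For example, take a double cover of an elliptic curve ramified at $y_2$ and one other point. Then $K_B-2y_2$ is the pullback of a square root of the difference of the branch points, and this root can be given order $k$.
- (ii) If $k=2$, take $h=g-1$ and a general primitive point of $\mathcal H^2_h(4h-4)$.
- (iii) If $\varepsilon=1$, take $h=g-1$ and a general point of the odd component of $\mathcal H^1_h(2h-2)$.
- (iv) If $k=1$ and the poles have total order $m\ge2$, take $h=0$ and put all poles on $B$.

Set $m=0$ in cases (i)–(iii). Let $y_j-y_{j-1}$ have exact order $N_j=k(2j-2)+m$. Put all remaining markings on a rational tail at $y_g$, and contract unstable rational components. In the spin cases we also use the variant in which $y_g-y_{g-1}$ has order $N_g/2$.

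The curve $X$ carries a twisted $k$-differential with levels descending from $B$. The global residue condition follows from the residue theorem in case (iii) and is empty otherwise. So $X$ lies in the closure of a primitive component.

The two variants lie in different components. Indeed, consider the theta characteristic $\mathcal O(\sum\frac{m_i}2z_i)\otimes\omega^{(1-k)/2}$. (In the second spin case, glue the two poles and sum over the zeros only.) Its limit on $E_g$ is $\frac{N_g}2(y_g-y_{g-1})$, which is trivial for exactly one variant. The limits on the other components agree, so the parities differ.

*Property 1.* In a smoothing of $X$, insert a rational curve at each node. Extend $\mathcal O(\sum d_iz_i)$ with degree 1 on these curves and degree $g(W)-1$ on each component $W$ of $X$. Then $h^0$ is at most the sum of the $h^0$ on the components $W$.

The component $B$ contributes $h^0((h-1)y_h)$, which is 1 in (i)–(iii) and 0 in (iv). On $E_j$ the bundle is $(j-1+d^-)(y_j-y_{j-1})$. Here $d^-=-\sum_{m_i<0}d_i\in[0,m]$ in (iv), and $d^-=0$ otherwise. In (i) and (ii) this bundle is never trivial. In (iii) there is only one $E_j$. In (iv) it is trivial only for $j=1$ with $d^-\in\{0,m\}$, or for $j=g$ in the variant, where $d^-=m/2$. This proves property 1.

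*Property 2.* Let $G=g$ and $X'=X$ if $g$ is odd. If $g$ is even, let $G=g+1$, and obtain $X'$ by attaching an elliptic tail at a general point of $E_g$. We claim that $X'$ has no limit pencil of degree $(G+1)/2$.

Suppose it has one. Let $\rho_j$ be the number $\rho$ of (F3) at $y_j$, computed with $\gamma=j$ for the aspect on the side of $B$. Additivity gives $\rho_{g-1}<0$. In (ii) and (iii) this contradicts (F3).

In (i) we have $\rho_2\ge0$, since $y_2$ is not a Weierstrass point. In (iv) we have $\rho_1\ge0$. For later $j<g$, we have $\rho_j\ge\rho_{j-1}$ unless $N_j$ divides $b_1-b_0$. In that event $\rho_j\ge b_1-b_0-j-1\ge0$, because $N_j>j$. So $\rho_{g-1}\ge0$, and the claim follows.

Thus $X'$ avoids the Brill–Noether divisor, whose class is a positive multiple of $(G+3)\lambda-\frac{G+1}6\delta_0-\sum i(G-i)\delta_i$ [HM, EH]. For even $g$, pull this divisor back to $\overline{\mathcal M}_{g,1}$, intersect with a general ample $\mathbb Q$-divisor close to the nef class $\psi$, and push forward. The result does not contain the image of $Z$. Its class is arbitrarily close to a multiple of
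$$(g+4)\lambda-\tfrac{g+2}6\delta_0+\tfrac g{2g-2}(12\lambda-\delta)-\sum_{i\ge1} c_i\delta_i,\qquad c_i\ge g.$$
In either parity, scale the class so that $\delta_0$ has coefficient $-1$. Then $\lambda$ has coefficient less than $6.12$, and each other $\delta_i$ has coefficient less than $-5.8$. Adding boundary divisors and a general multiple of $\lambda$ gives $\mathfrak B$.

By Lemma 2.1 the components we constructed are non-hyperelliptic. By (F2), $Z$ is one of them up to relabelling.

*Property 3.* The general curve of $Z$ is neither hyperelliptic nor bielliptic. The other curves with automorphisms form a locus of dimension less than $2g-2\le\dim Z$, and an automorphism has finitely many fixed points. ∎

## 3. The canonical class

Let $Y$ be a smooth projective model of $Z$ with a morphism to $\overline M_{g,n}$. For divisor classes on $Y$, write $A\le A'$ if $A'-A$ is pseudo-effective. We use the following pulled-back classes:

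- $\lambda$, $\delta$ and $\kappa=12\lambda-\delta$ from $\overline{\mathcal M}_g$;
- $\omega_i$, the class $\psi$ on $\overline{\mathcal M}_{g,1}$ at the $i$-th marking, and $\Omega=\sum\omega_i$;
- $\delta_{0,I}$, the class of curves with a rational tail carrying the markings $I$, and $\Delta_{ij}=\sum_{I\ni i,j}\delta_{0,I}$.

The classes $\lambda,\kappa,\omega_i$ are nef. To have a universal stable curve $\pi$, we pass to a finite normal cover $S\to Y$ and freely discard subsets of codimension two. Divisor classes on $S$ are pushed to $Y$ and divided by the degree.

Let $q$ be a relative $k$-differential with horizontal divisor $\sum m_iz_i$. Let $\eta$ be a local $k$-th root of $q$, and put $z=\sum z_i$. The formula $\nabla\alpha=\eta\,d(\alpha/\eta)$ defines a relative logarithmic connection on $\omega$. It gives a map of vector bundles
$$\nabla:\ \mathbb E=\pi_*\omega\longrightarrow Q=\pi_*\omega^2(z).$$
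The kernel has rank $\varepsilon$. Call its class $\xi$, so that $\xi=0$ if $\varepsilon=0$. Let $W$ be the saturation of the image, and put $F=Q/W$.

The bundle $Q$ is the pullback of the logarithmic cotangent bundle of $\overline{\mathcal M}_{g,n}$. Generically, $W$ is the conormal bundle of $Z$ (compare [Po, BCGGM]). Indeed, a tangent vector $v\in H^1(T_C(-z))$ to $Z$ is killed by $v\mapsto d(\iota_v\eta)/\eta\in H^1(\mathcal O_C)$. This map is Serre dual to $-\nabla$, and the dimensions agree by (F1).

### Local notation

Let $D\subset Y$ be a prime divisor with equation $t$ at a general point. Orders of vanishing are normalized so that $t$ has order 1. Let $r$ be minimal such that the family has stable reduction over $t^{1/r}$. The deck transformation induces an automorphism $\sigma$ of order $r$ of the central fibre $C_0$, fixing the markings.

Let $\Gamma$ be the dual graph of $C_0$. A node $xy=t^\ell$ gives an edge of length $\ell$. *Special points* are markings and branches of nodes.

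The *depth* $u(v)$ of a vertex is $1/k$ times the order of $q$ along its component $C_v$. Let $q_v$ be the leading term of $q$ there. The *slope* at a special point $x$ is $p_x=1+\mathrm{ord}_x(q_v)/k$. The function $u$ is linear on edges, with outgoing slope $p_x$. The slopes at $v$ sum to $2g_v-2+n_v>0$, so every vertex has a special point of positive slope.

The *core* of $\Gamma$ is obtained by deleting the rational tails. Let $\delta_{ns}$, $\delta_{sep}$ and $\delta_{ev}$ be the total lengths of the core edges that are nonseparating, separating, and of slope in $2\mathbb Z$, respectively. For a tail edge $e$, let $I_e$ be the set of markings beyond it.

Let $T$ be the length of the torsion of $\operatorname{coker}\nabla$ along $D$. Let $J\ge0$ be the order of vanishing of $\det F\to K_Y(D)$. For each of these local quantities, the same symbol also denotes the divisor having it as coefficient at every $D$. For example, $\delta=\delta_{ns}+\delta_{sep}$.

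We have $c_1(W)=\lambda-\xi+T$ and $c_1(Q)=13\lambda-\delta+\Omega+\sum(|I|-1)\delta_{0,I}$. Therefore
$$K_Y=\kappa+\Omega+\sum_I(|I|-1)\delta_{0,I}-(T-\xi)+\sum_D(J-1)D. \tag{3.1}$$

### Almost flat sections

Work over a general disc transverse to $D$. Call a connected subgraph $H$ *holomorphic* if $q$ has a holomorphic $k$-th root $\eta_H$ on the corresponding part of the nearby smooth fibres.

For rational $\tau>0$, let $K^\tau\subset\mathbb E_0$ consist of the values of sections $\alpha$ with $\nabla\alpha\in t^\tau Q$. By the Smith normal form,
$$T=\int_0^\infty(\dim K^\tau-\varepsilon)\,d\tau. \tag{3.2}$$

**Lemma 3.1.** *Consider the pairs $(c,H)$ where $H$ is a holomorphic component of the subgraph spanned by $\{u<c+\tau\}$ and $\min_Hu=c$. The reductions of the forms $t^{-c}\eta_H$, extended by zero, are a basis of $K^\tau$.*

*Proof.* By base change and blowing up nodes we may subdivide $\Gamma$ at rational points. This does not change $\mathbb E$ or $Q$.

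Given $(c,H)$, the form $t^{-c}\eta_H$ is holomorphic near the subcurve of $H$, and it is divisible by $t^\tau$ along the adjacent components. So it extends by zero to a flat section of $\omega/t^\tau\omega$. This lifts to $\mathbb E$ by cohomology and base change. The subgraphs $H$ are disjoint, so the reductions are independent.

Conversely, let $\nabla\alpha\in t^\tau Q$. Let $\operatorname{ord}\alpha\ge0$ be the order of $\alpha$, viewed as a piecewise linear function on $\Gamma$. Let $O$ be a component of $\{\operatorname{ord}\alpha<\tau\}$, and put $f=\alpha^k/q$.

Along the component corresponding to any rational point of $O$, the form $df/f=k\nabla\alpha/\alpha$ vanishes. So the leading term of $f$ there is constant. Hence $\operatorname{ord}\alpha-u$ has slope zero on $O$ and equals a constant $-c$. It follows that $O$ is a component of $\{u<c+\tau\}$, with $u\ge c$ on $O$.

Away from the markings, $t^{kc}f$ is a unit near the corresponding subcurve and is constant on it. So it has a $k$-th root, and $\alpha/f^{1/k}$ is a root $\eta_H$ of $q$. This root has no poles, since the leading terms of $q$ and $\alpha^k$ are proportional. Over $O$, the reduction of $\alpha$ is a multiple of that of $t^{-c}\eta_H$, which is zero unless $\min_Ou=c$. Outside the sets $O$, the reduction of $\alpha$ is zero. ∎

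## 4. The theta inequality

Let $R$ be the divisor whose coefficient at $D$ is $\sum_{\text{tail edges}}|I_e|\ell_e$ if $T>0$ at $D$, and 0 otherwise.

**Proposition 4.1.**
$$T-\xi+\tfrac14\delta_{ev}\ \le\ \lambda+\frac{g+2}{2g-2}\,\Omega+\frac5{2g-2}\,\kappa+\tfrac14R .$$

Write $\langle A,A'\rangle=\pi_*(A\cdot A')$. Let $\bar\omega$ be the pullback of the relative dualizing sheaf over $\overline{\mathcal M}_g$. It is nef. We need two standard inequalities.

First, if $N$ is a line bundle and $G\subset\pi_*N$ has rank $s$, then
$$c_1(G)\le\frac{s\,\langle N,\bar\omega\rangle}{2g-2} \tag{4.1}$$
(compare [Xi]). Indeed, $\det G\to(\pi_*N)^{\otimes s}$ gives an effective divisor on the $s$-fold fibre power. Intersect it with the $s$ pullbacks of $\bar\omega$ and push forward. In particular, $\xi\le\kappa/(2g-2)$.

Second,
$$2\Delta_{ij}\le\tfrac{g+1}{g-1}(\omega_i+\omega_j). \tag{4.2}$$
On a curve through a general point of $Y$, this follows from the Hodge index theorem for $(g-1)(z_i+z_j)-\bar\omega$, on the family with rational tails contracted. By [BDPP], this suffices.

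*Proof of Proposition 4.1.*

**A random rounding.** We use pivotal sampling [DT]. Start from the vector $(a_i/2)$. Choose two non-integral coordinates and move them in opposite directions until one becomes an integer, choosing the direction at random so that the move has mean zero. Repeat until a rounding $(d_i)$ is reached.

The errors $x_i=d_i-a_i/2$ have mean zero and variance at most $1/4$. Their covariance matrix is $\sum_{i<j}c_{ij}(e_i-e_j)(e_i-e_j)^{\mathsf T}$ with $c_{ij}\ge0$. Write $\mathbf E$ for expectation. Using (4.2), we get
$$\mathbf E\Big[\sum x_i^2\omega_i-2\sum_{i<j}x_ix_j\Delta_{ij}\Big]=\sum_{i<j}c_{ij}(\omega_i+\omega_j+2\Delta_{ij})\le\frac{g}{2g-2}\,\Omega. \tag{4.3}$$
Also $\mathbf E[x_I^2]\le|I|/4$, where $x_I=\sum_{i\in I}x_i$.

**A line bundle.** Over the divisors with $T=0$, contract the rational tails. Then resolve the total space. Write $\operatorname{div}(q)/k=\sum a_iz_i+U$ with $U$ vertical. Take $S$ so ramified that $U/2$ is integral on all components of the stable fibres. Put
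$$L_1=\mathcal O\big(\textstyle\sum d_iz_i+\lfloor U/2\rfloor\big),\qquad L_2=\omega\otimes L_1^{-1}.$$
These bundles have connections $\nabla:L_i\to L_i\otimes\omega(z)$ for which $1$, respectively $\eta$, is flat.

If $\varepsilon=1$, put $L=L_1$. Its flat sections are the constants, and they form a line bundle of class $\xi/2$. If $\varepsilon=0$, then $L_1$ and $L_2$ cannot both have a flat section on the generic fibre, since the product would be a holomorphic root of $q$. Let $L$ be one that has none.

Put $\Theta=-c_1(R\pi_*L)=-\lambda-\frac12\langle L,L-\omega\rangle$. We have $L_1-\omega/2=\sum x_iz_i-\{U/2\}$. The fractional part $\{U/2\}$ is supported on the chains resolving the nodes. Along such a chain its successive differences are $\{p_e/2\}$ or $\{p_e/2\}-1$, and they sum to zero. So the chain contributes $-\ell_e\phi_e$ to the self-intersection, where $\phi_e=\{p_e/2\}(1-\{p_e/2\})\le1/4$. Mumford's formula now gives
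$$\Theta=\frac\lambda2-\sum_e\ell_e\Big(\frac18-\frac{\phi_e}2\Big)+\frac12\Big(\sum x_i^2\omega_i-2\sum_{i<j}x_ix_j\Delta_{ij}+\sum_{\text{tail edges}}\ell_e\,x_{I_e}^2\Big),$$
where the edge sums run over uncontracted edges. By (4.3),
$$\mathbf E[\Theta]\le\frac\lambda2-\frac{\delta_{ev}}8+\frac g{4g-4}\,\Omega+\frac R8. \tag{4.4}$$

**Vanishing.** Let $T_1$ be the torsion length of $R^1\pi_*L$. Let $T_2$ be that of the cokernel of $\nabla:\pi_*L\to\pi_*(L\otimes\omega(z))$. We claim that
$$T_1+T_2\ge T/2\quad\text{at every }D. \tag{4.5}$$

We may assume $T>0$. Let $\tau/2$ lie in the value group of $S$, and let $(c,H)$ be as in Lemma 3.1. Enlarge $H$ to the corresponding component of $\{u<c+\tau\}$ in the resolved fibre. Multiply the flat generator of $L$ near $H$, namely $1$ or $\eta_H$, by $t^{-c/2}$.

The result is holomorphic, because $0\le d_i\le a_i$ at the markings of $H$. It has nonzero reduction where $u=c$. It is divisible by $t^{\tau/2}$ along the adjacent components. Thus $L/t^{\tau/2}L$ has $\dim K^\tau$ flat sections with independent reductions.

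Choose a sufficiently ample sum $A$ of general local sections, and consider
$$\pi_*L(A)\longrightarrow \pi_*\big(L(A)|_A\big)\oplus\pi_*\big(L\otimes\omega(z+2A)\big),$$
given by restriction and $\nabla$. The kernel has rank $\varepsilon$. The sections just constructed lift to the source, and their images are divisible by $t^{\tau/2}$. The jumps of $\dim K^\tau$ occur at differences of depths, which lie in twice the value group. So by (3.2), the cokernel has torsion length at least $T/2$.

Split off $\pi_*L$, the kernel of restriction, from the source. The matrix becomes block triangular, and its diagonal blocks have torsion lengths $T_1$ and $T_2$. It therefore has a minor of maximal rank and order $T_1+T_2$. This proves (4.5).

**Conclusion.** Let $j\le1+\varepsilon$ be the rank of $\pi_*L$ (Proposition 2.2). Let $G$ be the saturation of $\nabla(\pi_*L)$, which has rank $j-\varepsilon$. By duality,
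$$T_1+T_2-\xi/2=\Theta+c_1(G)+c_1\big(\pi_*(\omega\otimes L^{-1})\big).$$
By (4.1) and (4.5),
$$\frac{T-\xi}2\le\Theta+\frac{(2j-\varepsilon)\kappa+(j-\varepsilon)\Omega-\varepsilon\langle L,\bar\omega\rangle}{2g-2}.$$
We have $\mathbf E\langle L_1,\bar\omega\rangle=\kappa/2$. So the numerator has expectation at most $\frac52\kappa+\Omega$. Now apply (4.4). ∎

## 5. The local inequality

Fix a prime divisor $D$, and put
$$\Phi=J+T+\tfrac12(\delta_{ns}+\delta_{ev})+8\delta_{sep},\qquad\Phi'=J+6\delta_{ns}+12\delta_{sep}.$$

**Proposition 5.1.** *One of the following holds.*

- *(A) $\Phi\ge1$ and $\Phi'\ge1$.*
- *(B) $r=2$, and the unpointed stable curve is a limit of hyperelliptic or bielliptic curves.*
- *(C) $r=1$, and the core has no edges.*

The proof occupies this section. We may assume
$$J+(\text{total length of the core edges of slope }0)<1, \tag{5.1}$$
since otherwise (A) holds.

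### 5.1. Weights

An eigenvector of $\sigma$ has *weight* $\chi\in[0,1)$ if it transforms like $t^\chi$. We regard representations as multisets of weights and ignore the weight 0. The *age* is the sum of the weights. We write $\|\chi\|=\min(\chi,1-\chi)$.

Logarithmic forms on the base have an invariant frame. So a section of $F$ of weight $\chi$ maps to a multiple of $t^\chi$. Hence $J\ge\operatorname{age}(F_0)$.

Vertices will be counted up to $\sigma$. For a vertex $v$, let $M=M_v$ be the order of $\sigma$ on the normalization of the orbit of $C_v$. Let $h$ be the genus of the quotient, $\nu$ the number of orbits of special points, and $b$ the number of other orbits with nontrivial stabilizer. On rational tails $M=1$.

An orbit of points with stabilizer of order $e$ has a *rotation* $c\in\frac1e\mathbb Z/\mathbb Z$, of exact order $e$. It is the weight of a local coordinate under $\sigma^{M/e}$.

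An orbit of $m$ edges is *flipped* if $\sigma^m$ exchanges the branches. Flipped edges have slope 0. For an edge with ends $v,w$ and rotations $c,c'$, the equation $xy=t^\ell$ gives
$$m\ell\equiv c+c'\ \ (\text{unflipped}),\qquad m\ell\equiv c\ \ (\text{flipped}),\qquad\ell\ge\frac1{\operatorname{lcm}(M_v,M_w)}. \tag{5.2}$$
Congruences are modulo 1. By (5.1), flipped orbits have $e\ge2$. So they occur only where $M\ge4$.

A *plateau* is a holomorphic component $P$ of a level set of $u$ with no edge to smaller depth. It carries a section $\eta_P$ of $\omega_P$ that is nonzero on each component. So it has positive arithmetic genus and lies in the core.

**Every plateau is $\sigma$-invariant.** Suppose $P$ has $m\ge2$ translates $P_i$. They are pairwise non-adjacent, so $Q_0$ surjects onto $\bigoplus H^0(P_i,\omega_{C_0}^2(z))$.

For $\beta\in W_0$, the periods of $\beta/\eta_P$ on the smooth part of $P$ minus the special points vanish, because $\nabla\alpha/\eta$ is exact on nearby fibres. As $\beta$ ranges over $Q_0$, the forms $\beta/\eta_P$ include all of $H^0(\omega_P(2y))$, where $y$ is a node leading out of $P$. So the periods have rank at least 2, unless $P$ is a cycle of rational curves.

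In the first case, $F_0$ has a quotient induced from a representation of dimension at least 2, and $J\ge m-1$. In the second case, $\sigma^m$ fixes the product of the smoothing parameters of the cycle, so the edges of the $P_i$ have integral total length. Both contradict (5.1).

Let $\theta_P$ be the weight of $\eta_P$.

### 5.2. Decomposing $F_0$

For a vertex $v$, put $\mathrm{Reg}=\frac1M\mathbb Z/\mathbb Z$. For each of the $b$ non-special branch orbits $x$, put $X_x=\{\chi:(M/e)\chi\equiv c\}$. This is a coset of index $e$ in $\mathrm{Reg}$. For a flipped orbit of $m$ edges, put $X_x=\{\chi:m\chi\equiv\frac12\}$, a coset of index $2e$. Define
$$A_v=(2h-2+\nu)\,\mathrm{Reg}+\sum_{x\text{ non-special}}(\mathrm{Reg}-X_x)-\sum_{x\text{ flipped}}X_x .$$

Then $Q_0-\mathbb E_0\ge\sum_vA_v$. Indeed, on the normalization, the Lefschetz formula computes the trace of a nontrivial element on the difference of the Euler characteristics of $\omega^2(\text{special points})$ and $\omega$. The trace is minus the sum of the cotangent eigenvalues at the non-special fixed points. This gives the first two terms. The nodes add the representation on edges minus the representation on oriented edges.

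We next describe $W_0$, using the elder rule of persistent homology. Build $\Gamma$ in order of increasing depth, adding one orbit of components of a level set at a time. Each plateau starts a *bar*, and each holomorphic component of the graph built so far carries one bar.

When a piece is added, the adjacent holomorphic components are invariant, so they all merge into one component. If that component is holomorphic, the oldest of their bars continues. All their other bars end. When the bar of $P$ ends at depth $u(P)+\tau_P$, we *assign* it to one orbit of edges joining its component $H$ to the new piece, and to the deeper end $v$ of those edges. Put $\chi_P\equiv\theta_P-\tau_P$. This is the weight of $t^{-u(v)}\eta_H$, which gives a root of $q_v$ near the assigned nodes. So $\chi_P\in\frac1{M_v}\mathbb Z$.

By Lemma 3.1, the weights of $K^\tau$ are the $\theta_P$ with $\tau_P\ge\tau$. The equivariant Smith normal form therefore gives
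$$T=\sum_{\tau_P<\infty}\tau_P,\qquad W_0=\mathbb E_0-\sum_P[\theta_P]+\sum_{\tau_P<\infty}[\chi_P].$$

Call $v$ a *leaf* if $h=0$ and $v$ has exactly one unflipped special orbit. If a leaf lies in a plateau $P$, then $P$ is its orbit; in this case call $P$ a *leaf plateau* and put $B_v=A_v+[\theta_P]$. Otherwise put $B_v=A_v$. Let $V_v$ be $B_v$ minus the weights $\chi_P$ assigned to $v$. Then
$$F_0\ge\sum_vV_v+\sum_{P\text{ not a leaf plateau}}[\theta_P]. \tag{5.3}$$

For an assigned orbit $x$, put $X_x=\{\chi_P\}$, a coset of index $M$. Let $\mathcal X$ consist of the non-special branch orbits, the flipped orbits and the assigned orbits at $v$. Let $\nu_0$ be the number of remaining special orbits. Since some slope is positive, $\nu_0\ge1$. Apart from the possible term $[\theta_P]$,
$$V_v=(2h-2+\nu_0)\,\mathrm{Reg}+\sum_{x\in\mathcal X}(\mathrm{Reg}-X_x).$$

**$V_v$ has no negative multiplicities.** A negative multiplicity in this formula requires $h=0$, $\nu_0=1$, and a weight $\chi$ lying in every $X_x$. Near each $x\in\mathcal X$ there is then a flat form of weight $\chi$, with opposite residues on the two branches if $x$ is flipped.

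So the $\chi$-part of the local system of flat forms on the punctured quotient line has trivial monodromy around all punctures but one. It is therefore trivial. Its global section is holomorphic at the last orbit, whose slope is positive. Hence the component formed on adding $v$ is holomorphic.

If edges arrive at $v$ from smaller depth, they are all assigned, contrary to the rule that one bar continues. So $v$ is a leaf plateau with $\theta_P=\chi$, and the term $[\theta_P]$ restores the multiplicity to zero.

### 5.3. Contributions of vertices

Put
$$\Lambda_v=\operatorname{age}(V_v)+(\text{length of the flipped edges at }v),\qquad\tilde\Lambda_v=\Lambda_v+\sum_{P\text{ assigned to }v}\|\chi_P\|.$$
Both lie in $\frac1M\mathbb Z$. By (5.1) and (5.3), $\sum\Lambda_v<1$. Every weight $\chi$ of $B_v$ contributes at least $\|\chi\|$ to $\tilde\Lambda_v$. The formula for $A_v$ gives the following.

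**(a) $M=2$.** We have $\tilde\Lambda_v\ge(2h-2+\nu)/2$.

**(b) $M=3$.** We have $\tilde\Lambda_v\ge(2(2h-2+\nu)+b)/3$. Moreover $\tilde\Lambda_v\ge1/3$ unless $v$ is a rational leaf.

**(c) $M=4$.** Each flipped orbit has length at least $1/2$. The multiplicity of $1/2$ in $B_v$, plus the number of flipped orbits, is at least $2h-2+\nu+b\ge1$. So $\tilde\Lambda_v\ge1/2$. If $\tilde\Lambda_v<1$, then $h=0$, $\nu\le2$ and $\nu+b=3$.

**(d) $M\ge5$.** Then $h=0$, $\nu_0=1$, there are no flipped orbits, and $\mathcal X$ has two elements. The indices $e_1\le e_2$ of their cosets appear in this table.

| $(M;e_1,e_2)$ | $(5;5,5)$ | $(6;2,3)$ | $(6;2,6)$ | $(6;3,3)$ | $(6;3,6)$ | $(8;2,8)$ |
|---|---|---|---|---|---|---|
| $\Lambda_v\ge$ | $3/5$ | $1/3$ | $1/3$ | $1/2$ | $2/3$ | $3/4$ |

To prove (d), note that a coset $X$ of index $e$ satisfies $\operatorname{age}(\mathrm{Reg}-X)\ge(M/2-1)(1-1/e)\ge1$. Together with stability, this forces $h=0$, $\nu_0=1$ and $|\mathcal X|\ge2$. If two cosets have index 2, then $V_v$ contains all even multiples of $1/M$ and has age at least 1. Otherwise, writing $e_x$ for the indices, the bound
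$$\operatorname{age}(V_v)\ge(M/2-1)\Big(\sum_{x}(1-1/e_x)-1\Big)-\tfrac12$$
forces $|\mathcal X|=2$ and $(M-2)(1-1/e_1-1/e_2)<3$.

Now $V_v$ contains the complement of $X_1\cup X_2$. This is a nonempty union of cosets of size $M/\operatorname{lcm}(e_1,e_2)$, so that size is at most 2. What remains is the table and the triples $(6;6,6)$, $(8;2,4)$, $(10;2,5)$, $(12;2,3)$. Sum the complement, adding the length from (5.2) if an orbit is flipped. This gives the bounds in the table. It gives $\Lambda_v\ge1$ for the four other triples and whenever an orbit is flipped.

The same sums give one more fact.

**(e)** If $M\ge5$ and $\tilde\Lambda_v<1$, then one of the following holds:

- $v$ is a leaf whose special orbit is a fixed point;
- $v$ is a rational leaf with a free special orbit, $M\in\{5,6\}$, and $\tilde\Lambda_v\ge1/2$;
- $\nu=2$, $b=1$, and the type is $(5;5,5)$ with $\tilde\Lambda_v\ge4/5$, or $(6;2,6)$ with $\tilde\Lambda_v\ge2/3$.

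Suppose the core has no edges. No bar is assigned to its vertex, so $\tilde\Lambda_v=\Lambda_v<1$. As $g$ is large, (a)–(d) force $M=1$, or $M=2$ and $h\le1$. These are cases (C) and (B).

From now on the core has edges. For an edge between different orbits $v,w$, the table and (5.2) give
$$8\ell+\operatorname{age}V_v+\operatorname{age}V_w\ge1,\quad\text{or else}\quad\{M_v,M_w\}=\{3,4\}\text{ and }8\ell\ge\tfrac23. \tag{5.4}$$
For an edge within one orbit they give $6\ell+\operatorname{age}V_v\ge1$. Apply these bounds to a separating core edge, or to a shortest edge of a cycle. We get $\Phi'\ge1$.

It remains to assume $\Phi<1$ and deduce (B).

### 5.4. Paying for the assigned weights

If $P$ is not a leaf plateau, then $\theta_P$ occurs in (5.3), and $\theta_P+\tau_P\ge\|\chi_P\|$. We claim that for a leaf plateau with a finite bar, $\tau_P\ge\|\chi_P\|$.

Suppose not. Then $\chi_P\ne0$, so the $m$ edges leaving $P$ lie in the core. They lead to a single orbit $w$ and have length $\ell\le\tau_P$. By (b) and (c), $\Lambda_P\ge1/3$ if $M_P=3$, and $\Lambda_P\ge1/2$ if $M_P=4$.

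If $m=1$, the edge separates, and (5.4) gives $\Phi\ge1$. So $m\ge2$. Then $M_P\le4$ by (e), $m$ divides both $M_P$ and $M_w$, and
$$\Phi\ge\Lambda_P+\Lambda_w+(1+m/2)\,\ell .$$

- If $M_P=3$, this is at least $\frac13+\frac56$ for $M_w=3$, and at least $\frac23+\frac5{12}$ for $M_w=6$.
- If $M_P=4$, it is at least $\frac12+\frac12$ for $M_w\le4$, at least $\frac12+\frac13+\frac16$ for $M_w=6$, and at least $\frac12+\frac34$ for $M_w=8$.
- If $M_P=2$, then $\theta_P=\frac12$. So $\tau_P=\frac12-\chi_P<\frac14$, and $M_w\in\{6,8\}$. For $M_w=8$ we get $\frac34+\frac14$. For $M_w=6$, the condition $\nu_0=1$ shows that the bar is assigned to $w$, with $\chi_P=\frac13$. Then $\Lambda_w\ge\frac23$, and we get $\frac23+\frac13$.

This proves the claim. Consequently
$$1>\Phi\ge\sum_v\tilde\Lambda_v+\sum_{\text{unflipped core edges}}w_e\ell_e, \tag{5.5}$$
where $w_e=8$ for separating edges, $w_e=1$ for other edges of even slope, and $w_e=\frac12$ otherwise. Below, "contributes" refers to this sum.

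By (5.4) and (c), the core has no separating edge. There is also no leaf with $M\ge5$. Its special orbit would be free and would lead to a non-leaf with the same $M$, giving $\frac12+\frac23$ by (e). Hence
$$\tilde\Lambda_v\ge1-2/M\qquad\text{if }M\ge4,\text{ or if }M=3\text{ and }\nu\ge2. \tag{5.6}$$

### 5.5. End of the proof

Call an edge *fixed* if $\sigma$ fixes both of its branches. Every fixed core edge lies on a cycle of the quotient graph. We record three consequences of (5.2) and (5.6).

1. A path of fixed edges whose interior vertices have $M\le2$ has length congruent to the sum of the rotations at its two ends.
2. A cycle of fixed edges, together with its vertices with $M\ge3$, contributes at least $\frac12$. If there is no such vertex, its length is at least 1. If there is exactly one and it has $M=3$, we get $\frac13+\frac16$. Otherwise (5.6) suffices. The same holds for a path of fixed edges joining two vertices with $M=2$.
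3. An orbit of non-fixed edges whose ends have $M\le3$ has length at least 1.

**Case 1: a non-fixed edge meets a vertex $v$ with $M\ge4$.** By (5.6), $v$ is the only orbit with $M\ge4$. It has no free special orbit: those edges would return to the orbit of $v$, have slope 0, and have total length at least 1. So $M\ne5$.

Suppose $M=4$. By (c), $C_v$ is elliptic, with branch orders $(2,4,4)$. Then $B_v$ contains $\frac14$ or $\frac34$, so $\tilde\Lambda_v\ge\frac34$. The non-fixed branches form a pair, and there is at most one other special point. If the pair is flipped, then $g=2$, because the core has no separating edge. Otherwise the pair has length at least $\frac12$ and contributes $\frac14$. Both are impossible.

Suppose $M=6$. By (e), $C_v$ is elliptic, with branch orders $(2,3,6)$. It has one fixed special point and a pair of nodes. The pair has length at least $\frac13$ and leads to a vertex $w$ with $M_w=2$ and $\tilde\Lambda_w=0$.

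Any further core edge is fixed, by 3. By 2, a quotient cycle through it uses the pair. So that cycle contains a path of fixed edges from $w$ to $v$. By (5.6) and 1, the path has length $\equiv\frac12\pm\frac16$. The total contribution is then at least $\frac23+\frac16+\frac16$.

So the core is $v\cup w$. The bar assigned to $v$ starts at $w$, with $\theta=\frac12$ and $\chi\in\{\frac13,\frac23\}$. For both values, $\Phi\ge\Lambda_v+\tau+\frac16\ge1$, a contradiction.

**Case 2: there are non-fixed edges, and their ends all have $M\le3$.** By 3, they form a single orbit, which contributes at least $\frac12$ and has nonzero slope. So no vertex has $M\ge4$. The orbit joins distinct vertex orbits $v,w$ with $M_v=M_w\in\{2,3\}$. Both are single vertices, since otherwise they would have three orbits of non-fixed branches.

A further core edge would lie on a quotient cycle. This cycle would contribute another $\frac12$, by 2, or by (5.6) if it passes through $v$ and $w$ and $M_v=3$. So the core is $v\cup w$, and $\tilde\Lambda_v,\tilde\Lambda_w<\frac12$.

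If $M_v=3$, then (b) gives $g\le4$. If $M_v=2$, both quotients are rational by (a), and we are in case (B).

**Case 3: all edges are fixed.** Let $v_0$ be a deepest vertex of the core. Its special points of positive slope are not branches of core edges, so $\nu\ge3$ at $v_0$. Choose a cycle through $v_0$. By (a), (c), (e) and 2, we have $M_{v_0}\in\{1,3\}$. The cycle is not a loop, since loops have slope 0 and would bring the total to 1.

If $M_{v_0}=3$, then $\tilde\Lambda_{v_0}\ge\frac23$. So all other vertices have $M\le2$, and the cycle has length $\frac13$. It consists of two edges of length $\frac16$ leading to a vertex with $M=2$.

If $M_{v_0}=1$, consider the vertices on the cycle with $M\ge3$.

- If there are at least two, the first and the last each contribute $1-\frac2M+\frac1{2M}\ge\frac12$, counting their arcs to $v_0$. This is impossible.
- If there are none, the cycle consists of two edges of length $\frac12$.
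- Suppose there is exactly one, $v$. Type $(6;2,6)$ does not have two fixed nodes, and $M=5$ gives $\frac45+\frac15$. If $M=4$, both arcs have length $\frac14$. If $M=3$, then $\tilde\Lambda_v<\frac23$, so $C_v$ is elliptic with equal rotations and both arcs have length $\frac13$. Arcs this short are single edges.

In every case, $v_0$ is joined to a vertex $v$ by two edges of equal length $\ell$, with
$$(M_{v_0},M_v,\ell)\in\big\{(3,2,\tfrac16),\ (1,2,\tfrac12),\ (1,3,\tfrac13),\ (1,4,\tfrac14)\big\}.$$
The two edges therefore have the same slope $p\ge0$ at $v$. The two vertices contribute at least $1-2\ell$, and the edges at least $\ell$. Any further contribution of $\ell$ contradicts (5.5).

So $p$ is not an even integer, and $\tilde\Lambda_v=1-2/M_v$. Thus $v$ has $h=0$ and $\nu=2$, its genus equals $p$, and no bar is assigned to it.

If $M_v=3$, then $V_v=\mathrm{Reg}-[\frac13]$ has age $\frac23$, a contradiction. If $M_v=4$, then $C_v$ is elliptic. If $M_v=2$, then the nodes $x,x'$ are ramification points of a double cover of $\mathbb P^1$, and $p$ is odd. In both of these cases $(p-1)(x+x')$ is a canonical divisor. So $v$ is a plateau, not a leaf, with $\theta=1/M_v$.

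This weight occurs in (5.3). It has not been counted in the contributions of $v_0$ and $v$, except for at most $\frac13$ when $M_{v_0}=3$ and its bar ends at $v_0$. What remains is at least $\ell$, so $\Phi\ge1$. This contradiction proves Proposition 5.1. ∎

## 6. Proof of the theorem

In (3.1), write $-(T-\xi)=0.98(T-\xi)-1.98(T-\xi)$. Apply $\xi\le\kappa/(2g-2)$ to the first term and Proposition 4.1 to the second. For $g\ge300$,
$$\frac{0.98+9.9}{2g-2}<0.02,\qquad\beta:=1-0.99\,\frac{g+2}{g-1}>0 .$$
We obtain
$$K_Y\ge0.98\kappa-1.98\lambda+\beta\,\Omega+0.98T+0.495(\delta_{ev}-R)+\sum_I(|I|-1)\delta_{0,I}+\sum_D(J-1)D .$$
With $\mathfrak B$ as in Proposition 2.2,
$$0.98\kappa-1.98\lambda=0.0492\lambda+1.59\,\mathfrak B+0.61\,\delta_{ns}+8.242\,\delta_{sep}.$$
Hence $K_Y\ge0.0492\lambda+\beta\,\Omega+\sum_D(\Psi_D-1)D$, where
$$\Psi_D=J+0.98T+0.61\delta_{ns}+0.495\delta_{ev}+8.242\delta_{sep}+1.59\operatorname{ord}_D\mathfrak B+\sum_{\text{tail edges}}s_e\ell_e .$$
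Here $s_e=|I_e|-1\ge1$ if $T=0$, and $s_e=0.505|I_e|-1\ge0.01$ if $T>0$. All terms of $\Psi_D$ are nonnegative. We check that $\Psi_D\ge1$ in each case of Proposition 5.1.

**(A)** We have $\Psi_D\ge0.98\,\Phi+0.02\,\Phi'\ge1$.

**(B)** Lemma 2.1 and $r=2$ give $\operatorname{ord}_D\mathfrak B\ge(g-1)/2$.

**(C)** All lengths are integers, and so is $T$. If $C_0$ is smooth, then $F$ maps to regular forms, so $J\ge1$. If there is a tail and $T=0$, the tail contributes at least 1. If $T\ge1$, then $\Psi_D\ge1$ unless $T=1$ and there is a single edge, with $\ell=1$ and $|I_e|=2$.

That last configuration does not occur. The core would be a plateau with a bar of length $p\ell=1$, so $p=1$. The differential on the tail would then be $\big(\frac{x-1}{x+1}\big)^{m_i}dx^k$, with the node at $\infty$. Its $k$-th root has nonzero residue there. But the period of $\eta$ along the vanishing cycle is zero, because $\eta$ is holomorphic on the side of the core.

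Therefore $K_Y\ge0.0492\lambda+\beta\,\Omega$. The right side is nef. It is also big, since $\lambda$ is ample on the Satake compactification of $M_g$ and $\Omega$ is ample on the fibres $C^n$. So $K_Y$ is big, and $Z$ is of general type. ∎

## References

- [AA] P. Apisa, J. Aygun, *Components of strata of k-differentials and their orbit closures*, arXiv:2604.26177.
- [Ba] I. Barros, *Uniruledness of strata of holomorphic differentials in small genus*, Adv. Math. 333 (2018).
- [BCGGM] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *Strata of k-differentials*, Algebr. Geom. 6 (2019).
- [BCM] A. Bud, D. Chen, M. Möller, *The Kodaira dimension of even spin strata of Abelian differentials*, arXiv:2410.18719.
- [BDPP] S. Boucksom, J.-P. Demailly, M. Păun, T. Peternell, *The pseudo-effective cone of a compact Kähler manifold and varieties of negative Kodaira dimension*, J. Algebraic Geom. 22 (2013).
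- [Bo] C. Boissy, *Connected components of the strata of the moduli space of meromorphic differentials*, Comment. Math. Helv. 90 (2015).
- [Bu1] A. Bud, *Maximal gonality on strata of differentials and uniruledness of strata in low genus*, Bull. Lond. Math. Soc. 53 (2021).
- [Bu2] A. Bud, *Brill–Noether loci and strata of differentials*, arXiv preprint (2024).
- [Bul] E. Bullock, *Subcanonical points on algebraic curves*, Trans. Amer. Math. Soc. 365 (2013).
- [CCM] D. Chen, M. Costantini, M. Möller, *On the Kodaira dimension of moduli spaces of Abelian differentials*, Camb. J. Math. 12 (2024).
- [CG] D. Chen, Q. Gendron, *Towards a classification of connected components of the strata of k-differentials*, Doc. Math. 27 (2022).
- [CR] B. Carasca, V. Robu, *Unirationality of meromorphic differential strata*, arXiv:2611.20182.
- [DT] J.-C. Deville, Y. Tillé, *Unequal probability sampling without replacement through a splitting method*, Biometrika 85 (1998).
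- [EH] D. Eisenbud, J. Harris, *The Kodaira dimension of the moduli space of curves of genus ≥ 23*, Invent. Math. 90 (1987).
- [Ge] Q. Gendron, *The Deligne–Mumford and the incidence variety compactifications of the strata of $\Omega\mathcal M_g$*, Ann. Inst. Fourier 68 (2018).
- [HM] J. Harris, D. Mumford, *On the Kodaira dimension of the moduli space of curves*, Invent. Math. 67 (1982).
- [KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).
- [La] E. Lanneau, *Connected components of the strata of the moduli spaces of quadratic differentials*, Ann. Sci. Éc. Norm. Supér. 41 (2008).
- [Po] A. Polishchuk, *Moduli spaces of curves with effective r-spin structures*, Contemp. Math. 403 (2006).
- [Xi] G. Xiao, *Fibered algebraic surfaces with low slope*, Math. Ann. 276 (1987).
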